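\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Sharp Lower Tails for Directed Polymers]{Sharp Lower Tails for Directed Polymers in an IID Field, from Large Deviations down to the Scale of the Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Z(T)$ be the partition function of a directed polymer in dimension $d\ge1$, at positive or zero temperature, with free energy $\lambda$. The field is IID, bounded below, and has an exponential moment. When its distribution function is log-concave, we prove that $\ln Z(T)\le(\lambda-\epsilon)T$ has probability $\exp(-(1+o(1))T^{d+1}I(\epsilon))$, uniformly over small $\epsilon$ for which $\epsilon T$ exceeds the scale of the fluctuations by an arbitrarily small power of $T$. Thus the large deviation rate function gives the exact constant in the moderate deviations. Without log-concavity, we determine the order of both tails from the variance, and show that the lower rate is the $(d+1)$-th power of the upper rate up to a factor $\epsilon^{o(1)}$. No solvability, curvature or existence of exponents is assumed.
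\end{abstract}
\maketitle

\section{Introduction and Statement of Results}
Let $\{V(t,x):(t,x)\in\Z\times\Z^d\}$ be IID under a probability measure $Q$. The letter $Q$ also stands for expectation. Our standing assumptions are:
\begin{enumerate}
\item[(AS0)] $V(0,0)$ is not constant;
\item[(AS1)] $V(0,0)$ is bounded below;
\item[(AS2)] $Q(e^{\mu_0V(0,0)})<\infty$ for some $\mu_0\in(0,1]$.
\end{enumerate}
For a nearest neighbor path $\gamma$ of $T$ steps from the origin of $\Z^d$, put $H_\gamma(T)=\sum_{t<T}V(t,\gamma(t))$. We treat two models together, the polymer and last-passage percolation:
$$Z(T)=(2d)^{-T}\sum_\gamma e^{H_\gamma(T)}\qquad\text{or}\qquad Z(T)=\max_\gamma e^{H_\gamma(T)}.$$
By superadditivity, $Q(\ln Z(T))/T$ converges to its supremum $\lambda<\infty$. In the second model we assume $\lambda<\operatorname{ess\,sup}V(0,0)$, so that the upper tail is not empty. In the first model this is automatic. The lower and upper rates are
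$$R_\epsilon(T)=-\ln Q(Z(T)\le e^{(\lambda-\epsilon)T}),\qquad R^+_\epsilon(T)=-\ln Q(Z(T)\ge e^{(\lambda+\epsilon)T}).$$

For fixed small $\epsilon$, the upper rate has order $T$ and the lower rate has order $T^{d+1}$. This asymmetry goes back to Kesten \cite{K}. Cranston, Gauthier and Mountford \cite{CGM} and Ben-Ari \cite{BA} found how the second order changes when (AS1) is dropped. For planar first-passage percolation, Basu, Ganguly and Sly \cite{BGS} proved by a dilation argument that the volume order rate has a limit, and Verges \cite{Ve} obtained a large deviation principle for the metric in all dimensions. In all these works $\epsilon$ is fixed.

One expects the large deviations to join the tails of the typical fluctuations as $\epsilon\to0$. If the fluctuations have size $T^\chi$, this predicts the tail exponents $1/(1-\chi)$ and $(d+1)/(1-\chi)$. The first is Zhang's relation \cite{HZ}. The second was derived on hierarchical lattices and conjectured on $\Z^{1+d}$ by Monthus and Garel \cite{MG}. For solvable models with $d=1$, exact constants in the moderate lower tail are known \cite{LMR,BDMMZ}. For general planar last-passage percolation, Ganguly and Hegde \cite{GH} obtained the exponents $3/2$ (up to a logarithm) and $3$, assuming a curved limit shape and tail bounds on the scale $T^{1/3}$.

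We prove the matching, with the exact constant, for non-solvable models in every dimension. For real $n\ge1$ let
$$\sigma(n)=1\vee\max_{T\le n}\sqrt{\operatorname{Var}\ln Z(T)},\qquad \ell=\ell(\epsilon)=\min\{T\in\N:\sigma(T)\le\epsilon T\}.$$
The main theorem requires a convex negative tail:
\begin{enumerate}
\item[(AS3)] $x\mapsto-\ln Q(V(0,0)\le -x)\in[0,\infty]$ is convex.
\end{enumerate}
This holds for exponential, gamma and uniform fields, and for every log-concave density. It is assumed only where stated.

\begin{theorem}\label{th:exact}
Assume (AS3). For small $\epsilon$, the limit $I(\epsilon)=\lim_{T}R_\epsilon(T)/T^{d+1}$ exists in $(0,\infty)$. There is $a=a(d)>0$ such that for every $\delta>0$, all sufficiently small $\epsilon$ and all $T\ge\ell^{1+\delta}$,
$$\left|\frac{R_\epsilon(T)}{T^{d+1}I(\epsilon)}-1\right|\le\Big(\frac{\ell}{T}\Big)^a.$$
\end{theorem}

In particular, the ratio tends to $1$ along any $\epsilon=\epsilon_T\to0$ with $\epsilon_TT\ge T^\delta\sigma(T)$ for some $\delta>0$. The second theorem gives the size of both rates for general fields.

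\begin{theorem}\label{th:order}~
\begin{enumerate}
\item[(i)] For every $\delta>0$, all sufficiently small $\epsilon$ and all $T\ge\ell^{1+\delta}$,
$$\ell^{-\delta}\le\frac{R^+_\epsilon(T)}{T/\ell}\le\ell^{\delta},\qquad \ell^{-\delta}\le\frac{R_\epsilon(T)}{(T/\ell)^{d+1}}\le\ell^{\delta}.$$
\item[(ii)] If $\liminf_{T}\sigma(sT)/\sigma(T)>1$ for some $s>1$, then there is $C$ such that both ratios lie in $[1/C,C]$ whenever $\epsilon\le1/C$ and $T\ge C\ell$.
\end{enumerate}
\end{theorem}

Let $I^+(\epsilon)=\liminf_TR^+_\epsilon(T)/T$, and without (AS3) define $I(\epsilon)$ as a lower limit too. Two corollaries follow at once from Theorem \ref{th:order} and the definition of $\ell$.

\begin{corollary}
We have $\ln I(\epsilon)/\ln I^+(\epsilon)\to d+1$ as $\epsilon\to0$. If $\sigma(T)=T^{\chi+o(1)}$, then
$$I^+(\epsilon)=\epsilon^{1/(1-\chi)+o(1)},\qquad I(\epsilon)=\epsilon^{(d+1)/(1-\chi)+o(1)}.$$
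\end{corollary}

\begin{corollary}
If $\sigma(T)\asymp T^\chi$ with $\chi>0$, then for $C\le s\le T^{1-\chi}/C$,
\begin{align*}
-\ln Q(\ln Z(T)\ge\lambda T+sT^\chi)&\asymp s^{1/(1-\chi)},\\
-\ln Q(\ln Z(T)\le\lambda T-sT^\chi)&\asymp s^{(d+1)/(1-\chi)}.
\end{align*}
\end{corollary}

We do not determine $\chi$ or verify the growth condition in (ii). Theorem \ref{th:exact} and Theorem \ref{th:order}(i) need neither.

Here is the method. We define an energy scale and a transversal scale from positive moments of the point-to-point partition function. Upper tail bounds then hold by definition, whatever the limit shape looks like. The difficulty is to show that points can also be joined at a cost on the same energy scale. We do this by an induction on scales, in the spirit of Alexander's work on rates of convergence \cite{Al} and Chayes's work on critical first-passage percolation \cite{Ch}. The lower bound on the rate then comes from a family of separated channels, a multi-scale form of the independence argument of \cite{BA}. The upper bound uses the FKG inequality on blocks, as in \cite{GH}, at record scales, a device taken from \cite{BSS}. See \cite{ABR} for a related induction in rotationally invariant models.

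For Theorem \ref{th:exact} we compare two times whose ratio is at most $2$. We fix the free energy profile at negligible cost, smooth it using Pr\'ekopa's theorem, and rebuild it on the new scale. The idea of dilating comes from \cite{BGS}. Here we can also contract, and the error is a power of $\ell/T$, so it can be summed over dyadic scales.

\section{Proofs}
We write $u=(t_u,x_u)$ for a site of $\Z^{1+d}$ and $\|\cdot\|$ for the maximum norm on $\Z^d$. Let $\LL$ be the lattice of sites with even coordinate sum. Put $\xi(u)=e^{V(u)-\lambda}/(2d)$ in the first model and $\xi(u)=e^{V(u)-\lambda}$ in the second. The weight of a path is the product of $\xi$ over its sites, the last one excluded. The weight of a family of paths is the sum of their weights in the first model and the maximum in the second.

Let $L(u,v)\in[-\infty,\infty)$ be the logarithm of the weight of the paths from $u$ to $v$, and let $L_{\cR}$ be its analogue for paths inside $\cR$. For sets, $L(A,B)=\max_{u\in A,v\in B}L(u,v)$. We often use that $L(u,v)\ge L(u,z)+L(z,v)$, and that
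\begin{equation}\label{eq:cut}
L(u,v)\le\max_{z\in S}\,(L(u,z)+L(z,v))+\ln|S|
\end{equation}
if all paths from $u$ to $v$ meet $S$. Put $F(T)=\ln Z(T)-\lambda T$ and $X(T)=\max_{t_v=T}L(0,v)$. Then $0\le F(T)-X(T)\le d\ln(2T+1)$ and $Q(F(T))\le0$.

For $0<\mu\le\mu_0$ and $h\ge0$ define
$$\Lambda(\mu,h)=\sup_{m\ge1,\,x}\frac1m\ln Q\big(e^{\mu L(0,(m,x))+hx_1}\big).$$
This function is finite by (AS2) and convex. Jensen's inequality gives $\Lambda(s\mu,sh)\le s\Lambda(\mu,h)$ for $s\le1$. Moreover, for a constant $c_0>0$,
$$\max(0,h-c_0\mu)\le\Lambda(\mu,h)\le\Lambda(\mu,0)+h.$$
Here nonnegativity follows from symmetry, Jensen's inequality and $Q(X(T))=o(T)$. The other lower bound comes from $m=1$.

Fix $\eta\in(0,1/2)$. Constants $c,C$ may depend on $\eta$, $d$ and the law of $V$. For real $n\ge1$ let
$$g(n)=\min\{g\ge2/\mu_0:\Lambda(1/g,0)\le1/n\},\qquad E(n)=A_0\max_{1\le m\le n}(n/m)^\eta g(m),$$
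where $A_0\ge2$ is the constant of Lemma \ref{lem:connect}. Since $g(n)\le g(sn)\le sg(n)$,
\begin{equation}\label{eq:E}
s^\eta E(n)\le E(sn)\le sE(n),\qquad s\ge1.
\end{equation}
Call $m$ a \emph{record} if $E(m)=A_0g(m)$. The largest maximizer $m(n)$ in the definition of $E(n)$ is a record, and $E(n)=(n/m(n))^\eta E(m(n))$. Put $\varpi(n)=\sup_{n'\le n}(n'/m(n'))^\eta\le n^\eta$.

The slope and the width at scale $n$ are
\begin{equation}\label{eq:theta}
\theta(n)=\inf_{h>0}\frac{\Lambda(1/E(n),h)+1/n}{h},\qquad w(n)=n\theta(n).
\end{equation}
Replacing $h$ by $h/E(n)$ shows that $\theta$ is non-increasing. The bounds on $\Lambda$ give $\min(1,E(n)/(c_0n))\le\theta(n)\le1$. Hence $w(n)\ge cn^\eta$, uniformly in $A_0$. Some $h$ satisfies $\Lambda(1/E,h)+1/n\le2\theta h$, and necessarily $h\ge1/(2w)$. By convexity $\Lambda(1/E,1/(2w))\le2/n$, so
\begin{equation}\label{eq:moment}
Q\big(e^{L(0,(m,x))/E(n)}\big)\le\exp\Big(\frac{2m}n-\frac{\|x\|}{2w(n)}\Big).
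\end{equation}

We measure lower tails by
$$[Y]=\inf\{b>0:Q(Y<-bs)\le2e^{-s}\text{ for all }s\ge0\}.$$
Let $\kappa=1/(9d)$. Call $(m,x)\in\LL$ \emph{admissible} if $m\ge1$ and $\|x\|\le\kappa w(m)$. The next three lemmas are proved in the appendix.

\begin{lemma}\label{lem:connect}
For a suitable $A_0$ the following hold, where $n\ge5$, $E=E(n)$ and $w=w(n)$.
\begin{enumerate}
\item[(i)] $[L(0,v)]\le CE(t_v)$ for admissible $v$.
\item[(ii)] If $\cB$ is a translate of $[0,n)\times[0,w)^d$, then $Q(e^{\Xi(\cB)})\le C$, where
$$\Xi(\cB)=\sup_{u\in\cB\text{ or }v\in\cB}\Big\{\frac{L(u,v)}E-\frac{3(t_v-t_u)}n+\frac{\|x_v-x_u\|}{4w}\Big\}.$$
\item[(iii)] If $v=(m,x)\in\LL$, $m\le n$ and $\|x\|\le\kappa m\theta(n)$, then $[L_{\cR}(0,v)]\le CE$ for $\cR=[0,m]\times[-Cw,Cw]^d$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:record}
For every sufficiently large record $m$ there is an integer $N\in[m,Cm]$ with $Q(X(N)\ge cE(m))\ge c$.
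\end{lemma}

\begin{lemma}\label{lem:var}
For $K,n\ge1$, $\sigma(Kn)\le CK^{2/3}E(n)$.
\end{lemma}

Lemma \ref{lem:connect} gives $\|X(T)\|_2+\|F(T)\|_2\le CE(T)$. For the negative parts, use the admissible point $(2\lfloor T/2\rfloor,0)$ and (AS1). Since $Q(F(N))\le0$, Lemma \ref{lem:record} gives $E(m)\le C\sigma(Cm)$ for all records. Therefore
\begin{equation}\label{eq:sigma}
c\sigma(n)\le E(n)\le C\varpi(n)\sigma(n),\qquad E(Kn)\le CK^{2/3}E(n).
\end{equation}
For the last bound let $m=m(Kn)$. If $m\le n$, then $E(Kn)\le K^\eta E(n)$. Otherwise Lemma \ref{lem:var} gives $E(m)\le C\sigma(Cm)\le C(m/n)^{2/3}E(n)$, which suffices.

For a time $s$ and $b\in(0,1]$, subtract $b\|x_u\|/(4w)$ inside the braces in (ii), and let $\Xi_{s,b}\ge0$ be the supremum over all $u,v$ with $t_u=s$. Summing (ii) over boxes gives $Q(e^{\Xi_{s,b}})\le Cb^{-d}$. For $t_u=s$ and $t_v=T$ we have
\begin{align}
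L(0,u)&\le E\big(\Xi_{0,1}+3s/n-\|x_u\|/(4w)\big),\label{eq:one}\\
L(0,u)+L(u,v)&\le(1-b)L(0,u)+E\big(\Xi_{0,1}+\Xi_{s,b}+3(bs+T-s)/n\big).\label{eq:two}
\end{align}

In the three propositions below, $\epsilon$ is small and $n,k$ are defined by
\begin{equation}\label{eq:nk}
E(n)=\epsilon n,\qquad k=T/n.
\end{equation}
A solution $n\ge1/\epsilon$ exists by \eqref{eq:E} and \eqref{eq:sigma}.

\subsection{Lower Bound}
\begin{prop}\label{pr:lower}
If $k\ge C$, then $R^+_\epsilon(T)\ge ck$ and $R_\epsilon(T)\ge ck^{d+1}$.
\end{prop}

The main ingredient is a point-to-point estimate.

\begin{lemma}\label{lem:fan}
Let $n\ge5$ and $k\ge1$ be arbitrary. If $v=(m,x)\in\LL$, $m\le kn$ and $\|x\|\le\frac\kappa2m\theta(n)$, then
$$Q(L(0,v)\le-CkE(n))\le e^{-k^{d+1}}.$$
\end{lemma}
\begin{proof}
We may take $k\in\N$. Let $l_i=2^il_0$, with $l_0$ a large integer, and $w_i=w(3l_i)$. If $m\le6kl_0$, then (AS1) suffices. Otherwise let $p\ge1$ be maximal with $2k(l_0+\dots+l_p)\le m$. Then $3l_p\le n$. Divide $[0,m]$ into stages of levels $0,1,\dots,p,p,\dots,1,0$. A stage of level $i$ consists of $k$ blocks with integer lengths in $[l_i,3l_i]$.

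Let $f(0)=0$. Across a block of level $i$, let $f$ increase by $\kappa w_i/(12k)$ in the first $p+1$ stages and decrease by this amount in the others. Thus $f(m)=0$. For $y\in C_1\Z^d\cap[0,k)^d$, channel $y$ starts at $0$ and ends at $v$. At each block boundary $t$ it passes through a point of $\LL$ within distance $2$ of $tx/m+f(t)y$. Its displacement over a block of length $b$ and level $i$ is at most
$$\tfrac\kappa2b\theta(n)+\kappa w_i/12+4\le\kappa b\theta(3l_i).$$
By Lemma \ref{lem:connect}(iii), the crossing inside a tube of radius $Cw_i$ has logarithmic weight $Y$ with $[Y]\le CE(3l_i)$.

On level $i\ge1$ we have $f\ge\kappa w_{i-1}/12\ge\kappa w_i/24$. So for a large integer $C_1$ the tubes of different channels are disjoint, and the crossings of level $i$ are independent. By Markov's inequality, the sum of their negative parts exceeds $C(p-i+2)k^{d+1}E(3l_i)$ with probability at most $e^{-(p-i+2)k^{d+1}}$. These probabilities add up to at most $e^{-k^{d+1}}$. Level $0$ costs each channel at most $Ck$, by (AS1). There are at least $ck^d$ channels. Outside the exceptional events, one of them therefore loses at most $Ck\sum_i(p-i+2)E(3l_i)$. By \eqref{eq:E} this is at most $CkE(n)$.
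\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lower}]
Put $n'=Kn$ and $k'=k/K\ge1$. By \eqref{eq:one}, $Q(F(T)\ge Ck'E(n'))\le e^{-k'}$. By Lemma \ref{lem:fan} with $v=(2\lfloor T/2\rfloor,0)$, $Q(F(T)\le-Ck'E(n'))\le e^{-k'^{d+1}}$. Finally, $k'E(n')\le CK^{-1/3}\epsilon T$ by \eqref{eq:sigma}. Take $K$ to be a large constant.
\end{proof}

\subsection{Upper Bound}
\begin{prop}\label{pr:upper}
If $k\ge C$, then $R^+_\epsilon(T)\le C\varpi(n)k$ and $R_\epsilon(T)\le C(\varpi(n)k)^{d+1}$.
\end{prop}

We first produce deviations at a record scale.

\begin{lemma}\label{lem:strategy}
For every record $m$ and $j\in\N$ there are times $T_\pm\le Cjm$ with
$$Q(X(T_+)\ge cjE(m))\ge e^{-Cj},\qquad Q(X(T_-)\le-cjE(m))\ge e^{-Cj^{d+1}}.$$
\end{lemma}
\begin{proof}
Suppose first that $m$ is large. Write $E=E(m)$ and $w=w(m)$, and take $N$ from Lemma \ref{lem:record}. Restarting $j$ times from the best endpoint proves the first bound with $T_+=jN$.

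Since $Q(X(N))\le0$, we have $Q(X(N)_-)\ge cE$. Together with $\|X(N)\|_2\le CE$, this gives $Q(X(N)\le-2c_1E)\ge2c_1$ for some $c_1>0$. Put $s=2\lceil m/K\rceil$ and
$$Y=\max\{L(u,v):u\in\LL,\ t_u=s,\ \|x_u\|\le\kappa w/K,\ t_v=N\}.$$
The maximizing $u$ is admissible and independent of the field before time $s$. By Lemma \ref{lem:connect}(i) and \eqref{eq:E}, $Q(L(0,u)<-c_1E)\le c_1$ if the constant $K$ is large. Since $X(N)\ge L(0,u)+Y$, it follows that $Q(Y\le-c_1E)\ge c_1$.

Let $T_-=j(N-s)$. Impose translates of $\{Y\le-c_1E\}$ whose starting sets cover the sites of $\LL$ with $\|x\|\le Mjw$ at the times $i(N-s)$, $0\le i<j$. Require also that $\Xi_{0,1}\le Cj$, and that $\Xi_{t,1/2}\le Cj$ at each such time $t$, at scale $m$. All these events are decreasing. By FKG their intersection has probability at least $e^{-C(M)j^{d+1}}$.

Cut the paths at these times. If all cut points lie in $\|x\|\le Mjw$, the values of $L$ between them add up to at most $-c_1jE$. Otherwise \eqref{eq:one} and \eqref{eq:two} give the same bound, for a large constant $M$. The loss $jd\ln(2N+1)$ in \eqref{eq:cut} is at most $c_1jE/2$. This proves the second bound.

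For bounded $m$, use $\operatorname{ess\,inf}V<\lambda<\operatorname{ess\,sup}V$. It implies that $Q(X(N)\ge1)>0$ for some fixed $N$, which gives the first bound. For the second, impose $V\le\lambda-c$ on all sites reachable before time $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:upper}]
Let $m=m(n/K)$. By \eqref{eq:E} and \eqref{eq:sigma}, $E(m)/m\ge cK^{1/3}\epsilon$ and $E(m)\ge E(n)/(K\varpi(n))$. Apply Lemma \ref{lem:strategy} with the least $j$ such that $cjE(m)\ge4\epsilon T$. For a large constant $K$ we have $T_\pm\le T$ and $j\le C\varpi(n)k$. Note that $E(T)\le Ck^{-1/3}\epsilon T$.

For the upper tail, continue from the best endpoint at time $T_+$. With probability at least $1/2$ this loses at most $CE(T)$. For the lower tail, use \eqref{eq:two} at scale $T$ with $b=1/2$. It gives $F(T)\le X(T_-)/2+CE(T)$ on a decreasing event of probability at least $1/2$. The FKG inequality completes the proof.
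\end{proof}

\subsection{Rescaling}
\begin{prop}\label{pr:scale}
Assume (AS3). There is $a_0=a_0(d)>0$ such that, given $\delta>0$, the following holds when $\eta$ and then $\epsilon$ are small enough. Let $k\ge n^\delta$ and $\Theta=k^{a_0}$. If $T'=qT$ is an integer and $q\in[1/2,2]$, then
$$R_{(1-\Theta^{-1/2})\epsilon}(T')\le(1+C/\Theta)\,q^{d+1}R_\epsilon(T).$$
\end{prop}

We use Pr\'ekopa's theorem \cite{Pr}: marginals of log-concave functions are log-concave. Under (AS3), the quantile representation makes $V(u)$ a convex function of a variable $U(u)$ with density $e^y$ on $(-\infty,0)$. The variables $L_\cR(u,v)$ and $F(T)$ are convex and non-decreasing in $V$, hence convex in $U$. So for any finite family $Y_i$ of these variables,
\begin{equation}\label{eq:prekopa}
(y_i)\longmapsto-\ln Q(Y_i\le y_i\text{ for all }i)\quad\text{is convex}.
\end{equation}

Put $\Delta=\epsilon T=kE(n)$, $R=R_\epsilon(T)$, $\nu=k^{-1/4}$, and
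$$\rho=\Theta^{-d-5},\quad\omega=\frac{\rho^2}{\Theta^2},\quad\alpha=\frac{\omega^2}{\rho^2}=\frac\omega{\Theta^2},\quad\beta=\rho^{d+1}\alpha,\quad\tau=\frac{\beta^{d+2}}{\Theta^2}.$$
Choose $a_0$ so that $\tau=k^{-1/8}$. Note that $k$ is large and $\ln T\le C\ln k$. For small $\eta$, Propositions \ref{pr:lower} and \ref{pr:upper} give $ck^{d+1}\le R\le\Theta k^{d+1}$.

The deviation may be produced long before time $T$, so we work on dyadic time scales. Let $J$ be minimal with $2^{-J}T\le\Delta/\Theta$, and put $s_j=2^{j-J}T$ for $0\le j\le J$. If $\Delta/s_j\le E(5)/5$, let $n_j\in[5,n]$ be the least solution of $E(n_j)/n_j=\Delta/s_j$, and put $\Omega_j=s_j\theta(n_j)$. Otherwise put $\Omega_j=s_j$. Then
$$2\le J\le C\ln k,\qquad ck/\Theta\le\Omega_j\le s_j,\qquad\Omega_{j+1}\le2\Omega_j.$$
Write $|(t,x)|_j=\max(|t|/s_j,\|x\|/\Omega_j)$ and $\cD=\LL\cap[-100T,100T]^{1+d}$. Let $\cN$ be the decreasing event that, for all $j$ and all $u,v\in\cD$,
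\begin{equation}\label{eq:N}
\frac{L(u,v)}\Delta\le\nu+\min\Big\{0,\ \frac{2(t_v-t_u)}{s_j}-\frac{\|x_v-x_u\|}{2\Omega_j}\Big\}.
\end{equation}
By \eqref{eq:sigma}, $E(T)\ln T=o(\nu\Delta)$. Hence \eqref{eq:moment} at the scales $T$ and $n_j$, with a union bound, gives $Q(\cN)\ge1/2$. If $\Omega_j=s_j$, the minimum is $0$ whenever a path exists.

Fix a rounding map $\R^{1+d}\to\LL$ that commutes with translations by $\LL$ and moves points by a bounded distance. Fix also a smooth probability density $K_j$ supported in $|\cdot|_j\le\rho/2$, obtained by scaling one fixed density. For a function $h$ on $\LL$, let $K_jh$ be its composition with the rounding map, convolved with $K_j$. On $\LL$, $K_jh$ is a convex combination of translates of $h$ by vectors with $|\cdot|_j\le\rho$. If $|h|\le2$, then $K_jh$ has second derivatives at most $C\rho^{-2}$ in the coordinates $(t/s_j,x/\Omega_j)$.

The first step replaces the random profile by a deterministic one.

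\begin{lemma}\label{lem:profile}
There is an event $\cA$ with $-\ln Q(\cA)\le R+k^{(d+1)/2}$, and for $1\le j\le J$ there are nonrandom intervals $[a_j,b_j]\subset[0.4s_j,1.1s_j]$ and functions $h_j^\pm:\LL\cap\{0\le t\le2s_j\}\to[-1,1]$, with the following properties. Put $\varphi_j=K_jh_j^+$.
\begin{enumerate}
\item[(i)] The intervals have total length at most $T$, and their $3\rho s_j$-neighborhoods are disjoint.
\item[(ii)] On $\cA$, $L(u,v)/\Delta\le h_j^+(v)-h_j^-(u)+\nu$ for $u,v\in\cD$ with times in $[0,2s_j]$.
\item[(iii)] $|K_jh^+_j-K_jh_j^-|\le C\alpha$ wherever defined.
\item[(iv)] $\varphi_1(a_1,0)\ge-C/\Theta$, $\ \varphi_J(b_J,\cdot)\le-1+C/\Theta$, and $\varphi_{j+1}(a_{j+1},\cdot)\ge\varphi_j(b_j,\cdot)-C/\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h(u)$ be $L(0,u)/\Delta$ truncated to $[-1,0]$. Then
\begin{equation}\label{eq:clip}
h(v)\ge h(u)+\min(0,L(u,v)/\Delta).
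\end{equation}
For $b\in[\beta,1]$, call a time interval of length at most $bs_j$ \emph{$b$-bad} if it contains the times of some $u,v\in\cD$ with
$$\|x_v-x_u\|/\Omega_j\le\tfrac\kappa2(t_v-t_u)/s_j\quad\text{and}\quad L(u,v)<-C_2b\Delta.$$
Apply Lemma \ref{lem:fan} with the parameters $n_j$ and $bs_j/n_j\ge bk$. For large $C_2$, the interval is bad with probability at most $T^Ce^{-(bk)^{d+1}}$. If $n_j$ is undefined, it is never bad, by (AS1). Disjoint intervals are independent. So among at most $T$ disjoint intervals, more than $\Theta^2b^{-d-1}$ are bad with probability at most $e^{-\Theta^2k^{d+1}/2}$.

For each $j$ we use this for two kinds of intervals. The \emph{windows} form a maximal disjoint family of intervals of length $\Theta^{-d-4}s_j$ in $[0.8s_j,s_j]$, and for them $b=1/\Theta$. The intervals $[i\tau s_j,(i+3)\tau s_j)\subset[0,3s_j]$ form three disjoint families, and for them $b=\beta$. Let $\cA'$ be the event that $F(T)\le-\Delta$, that $\cN$ holds, and that no family has too many bad intervals. By FKG and $R\le\Theta k^{d+1}$, we have $Q(\cA')\ge e^{-R}/4$.

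Tile the times $[0,2s_j]$ by boxes of duration $\tau s_j$ and spatial side $\frac\kappa2\tau\Omega_j$. On each box let $h_j^+$ and $h_j^-$ be the maximum and minimum of $h$, rounded up and down to $-1+\beta\Z$. On $\cN$ we have $h=-1$ at these times when $\|x\|\ge11\Omega_j$. So only $C\tau^{-d-1}$ boxes matter. On $\cA'$ each $j$ has a window $W_j$ that is not bad. The data $(h_j^\pm,W_j)_{j\le J}$ take at most $\exp(C\tau^{-d-1}\ln^2k)$ values. Let $\cA\subset\cA'$ be the event corresponding to the most likely value. It has the required probability, and (ii) follows from \eqref{eq:N} and \eqref{eq:clip}.

Fix a configuration in $\cA$. By \eqref{eq:clip}, the maximum of $h$ on a box exceeds its minimum on the box two steps later by at most $C\beta$, unless the corresponding interval is bad. Summing along a column of boxes, the oscillations of $h$ add up to at most $C(\beta/\tau+\Theta^2\beta^{-d-1})\le C\beta/\tau$. Thus $\sum_u(h_j^+-h_j^-)(u)\le C\beta s_j\Omega_j^d$. Since $K_j\le C\rho^{-d-1}/(s_j\Omega_j^d)$, this proves (iii). It also shows that $|\varphi_j-K_jh|\le C\alpha$.

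Put $a_1=s_0$ and $b_J=(1+2\rho)T$. For $j<J$, let $b_j<a_{j+1}$ divide $W_j$ into thirds. Then (i) holds, since $\rho=\Theta^{-d-4}/\Theta$. The first bound in (iv) follows from (AS1) and $s_0\le\Delta/\Theta$. The second follows from $F(T)\le-\Delta$ and \eqref{eq:N}. For the third, any two sites in the supports of the two averages satisfy the cone condition in the window $W_j$. This window is not bad, so \eqref{eq:clip} applies.
\end{proof}

The second step bounds the cost of linear profiles. Let $\cB_j$ be the intersection of $\LL$ with $[0,2\lceil\omega s_j\rceil)\times[0,2\lceil\omega\Omega_j\rceil)^d$. For $p\in\R^{1+d}$, define the decreasing event
$$\cE_j(p)=\{L_{\cB_j}(u,v)/\Delta\le p\cdot(v-u)+C_3\alpha\ \text{ for all }u,v\in\cB_j\},$$
and put $\Phi_j(p)=-\ln Q(\cE_j(p))$. Let $\mathcal Z_j$ consist of the $z\in\LL$ with $t_z$ within $\rho s_j$ of $[a_j,b_j]$ and $\|x_z\|\le50\Omega_j$.

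\begin{lemma}\label{lem:local}
If $C_3$ is large, then
$$\sum_{j=1}^J\frac1{|\cB_j|}\sum_{z\in\mathcal Z_j}\Phi_j(\nabla\varphi_j(z))\le-\ln Q(\cA).$$
\end{lemma}
\begin{proof}
For $z\in\LL$ within $|\cdot|_j$-distance $\rho$ of $\mathcal Z_j$, let $e^{-G_j(z)}$ be the probability that the inequalities of Lemma \ref{lem:profile}(ii) hold for $L_{\cB_j+z}$ and all $u,v\in\cB_j+z$. These events contain $\cA$, and those of disjoint boxes are independent. Boxes with different $j$ are disjoint by Lemma \ref{lem:profile}(i). Averaging over the $|\cB_j|$ shifts of the tiling of $\LL$ by $\cB_j$ gives
$$\sum_j|\cB_j|^{-1}\sum_zG_j(z)\le-\ln Q(\cA).$$
By stationarity and \eqref{eq:prekopa}, the event
$$L_{\cB_j}(u,v)/\Delta\le K_jh_j^+(z+v)-K_jh_j^-(z+u)+\nu\quad\text{for all }u,v\in\cB_j$$
has probability at least $\exp(-K_jG_j(z))$. It is contained in $\cE_j(\nabla\varphi_j(z))$, by Lemma \ref{lem:profile}(iii), Taylor's formula and $\nu\le\alpha=\omega^2/\rho^2$. Now sum over $z$ and $j$.
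\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:scale}]
Put $t_0=0$ and $t_j=t_{j-1}+\lfloor q(b_j-a_j)\rfloor$. Then $t_j\le2.2s_j$ and $t_J\le T'$. Zone $j$ is $[t_{j-1},t_j]\times[-20\Omega_j,20\Omega_j]^d$. Let
$$\pi_j(t,x)=\big(a_j+(t-t_{j-1})/q,\ x/q\big),\qquad\psi_j=q\,\varphi_j\circ\pi_j.$$
Thus $\nabla\psi_j=(\nabla\varphi_j)\circ\pi_j$.

Cover zone $j$ by overlapping boxes $\cB_j+z'$, where $z'$ runs over a rectangular grid in $\LL$. Choose the spacings at least $1-C/\Theta$ times the sides of $\cB_j$, and so that every set of $|\cdot|_j$-radius $2\omega/\Theta$ centered in the zone lies in one box. The images under $\pi_j$ of the grid cells are disjoint. Each contains at least $(1-C/\Theta)q^{-d-1}|\cB_j|$ points of $\mathcal Z_j$. In the image of the cell at $z'$, choose $z$ minimizing $\Phi_j(\nabla\varphi_j(z))$, and impose the translate by $z'$ of $\cE_j(\nabla\varphi_j(z))$. Impose $\cN$ as well. By FKG and Lemma \ref{lem:local}, minus the logarithm of the probability of the intersection is at most
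$$(1+C/\Theta)q^{d+1}(R+k^{(d+1)/2})+\ln2\le(1+C'/\Theta)q^{d+1}R.$$
It remains to bound $F(T')$ on this intersection. By Taylor's formula, every box $\cB$ of zone $j$ satisfies
\begin{equation}\label{eq:barrier}
L_\cB(u,v)/\Delta\le\psi_j(v)-\psi_j(u)+C\alpha,\qquad u,v\in\cB.
\end{equation}

By \eqref{eq:N}, the paths that leave the zones before time $t_J$ have total weight at most $e^{-3\Delta}$. Cut each remaining path at the times $t_j$. In zone $j$, cut it also whenever its $|\cdot|_j$-distance from the last cut reaches $\omega/\Theta$. Each piece lies in a box $\cB$ determined by its first point. There are at most $(CT)^{(d+1)N}$ sequences of $N$ cut points, and $\ln T=o(\nu\Delta)$. Hence the weight of these paths up to time $t_J$ is at most $\exp(\Delta\max\Sigma)$. Here the maximum is over sequences of cut points, and
$$\Sigma=\sum_{\text{pieces}}\big(L_\cB(u,v)/\Delta+\nu\big).$$
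Let $P$ be the sum of $\|x_v-x_u\|/\Omega_j$ over all pieces in all zones. The number of pieces is at most $C(J+P)\Theta/\omega$. So \eqref{eq:N} gives $\Sigma\le CJ-P/4$. On the other hand, \eqref{eq:barrier} telescopes, and Lemma \ref{lem:profile}(iv) gives
$$\Sigma\le-q+C(J+P)/\Theta.$$
Use the first bound when $P$ exceeds a large multiple of $J$, and the second otherwise. In both cases $\Sigma\le-q+CJ/\Theta$. By \eqref{eq:N}, the times from $t_J$ to $T'$ add at most $2\nu\Delta$. Since $J\le C\ln k$, we obtain $F(T')\le-(1-\Theta^{-1/2})\epsilon T'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:exact} and Theorem \ref{th:order}}
Let $n$ be as in \eqref{eq:nk}. By \eqref{eq:sigma}, $\sigma(Kn)\le CK^{2/3}\epsilon n$, so $\ell\le Cn$. If $\ell\le n$, then \eqref{eq:sigma} also gives $\epsilon n\le C(n/\ell)^{2/3}\varpi(\ell)\epsilon\ell$. Hence
\begin{equation}\label{eq:nl}
c\ell\le n\le C\varpi(\ell)^3\ell\le C\ell^{1+3\eta}.
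\end{equation}

\begin{proof}[Proof of Theorem \ref{th:order}]
Part (i) follows from \eqref{eq:nl} and Propositions \ref{pr:lower} and \ref{pr:upper}, with $\eta$ small in terms of $\delta$ and $d$.

In part (ii), choose $\eta$ so that $\sigma(Kn)\ge cK^{2\eta}\sigma(n)$ for all $K,n\ge1$. For arbitrary $n$ let $m=m(n)$. If $Cm\le n$, then
$$c\sigma(n)\le E(n)\le C(n/m)^\eta\sigma(Cm)\le C'(m/n)^\eta\sigma(n).$$
So $n/m(n)$ is bounded, and therefore so is $\varpi$. The same estimates now give (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exact}]
For small $\eta$ and $\epsilon$, \eqref{eq:nl} shows that $T\ge\ell^{1+\delta}$ implies $k\ge n^{\delta/2}$ and $k\ge(T/\ell)^{1/2}$. Let $T,T'\ge\ell^{1+\delta}$ have ratio in $[1/2,2]$. By \eqref{eq:sigma}, doubling $\epsilon$ changes $n$ by a bounded factor. So Propositions \ref{pr:lower} and \ref{pr:upper} give $R_{2\epsilon}(T')\le\Theta^{1/4}R_\epsilon(T)$ when $\eta$ is small. By \eqref{eq:prekopa} the rate is convex in $\epsilon$, whence
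$$R_\epsilon(T')\le R_{(1-\Theta^{-1/2})\epsilon}(T')+\Theta^{-1/2}R_{2\epsilon}(T').$$
Proposition \ref{pr:scale} now yields
$$\frac{R_\epsilon(T')}{T'^{d+1}}\le\big(1+Ck^{-a_0/4}\big)\frac{R_\epsilon(T)}{T^{d+1}}.$$
The roles of $T$ and $T'$ can be exchanged. Summing the errors along $T,2T,4T,\dots$ shows that $\ln(R_\epsilon(T)/T^{d+1})$ converges and lies within $Ck^{-a_0/4}$ of its limit. The theorem follows with $a=a_0/10$.
\end{proof}

\section*{Appendix}
We need three auxiliary results. The first turns a positive probability into a tail bound.

\begin{lemma}\label{lem:explore}
Let $A,B\subset\cR$ be finite sets of sites, and let $t>0$ satisfy $t\ge\ln|\cR|$ and $\xi\ge e^{-t}$. Suppose that with probability at least $p$,
\begin{equation}\label{eq:good}
L_\cR(A,B)\ge-t,\qquad L_\cR(A,\cR)\le t,\qquad L_\cR(\cR,B)\le t.
\end{equation}
Then $[L_\cR(A,B)]\le Ct/p$, with $C$ absolute.
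\end{lemma}
\begin{proof}
For $y\ge0$ define $Y_y$ and $S_y$ recursively in time. The number $Y_y(v)$ is the weight of the paths from $A$ to $v$ whose sites, except the last, lie in $S_y$. The set is $S_y=\{v\in\cR:Y_y(v)\ge e^{-y}\}$. Both increase with $y$, and $A\subset S_y$. The recursion reads the field only on $S_y$. Resampling the field on $S_y$ therefore gives an IID field $V'$, independent of $S_y$ and $V|_{S_y}$.

We claim that $S'=S_{y+7t}$ meets $B$ whenever $V'$ satisfies \eqref{eq:good}. Suppose not. Let $b\in B$ be the endpoint of a pair achieving $L_\cR(A,B)$ for $V'$. Let $W(v)\le e^t$ be the weight of the paths from $v$ to $b$ in $\cR\setminus S_y$, which is the same for $V$ and $V'$. Decomposing at the last exit from $S_y$ yields a successor $v$ of a site of $S_y$ with $W(v)\ge e^{-3t}$. Also $Y_{y+7t}(v)\ge e^{-y-t}$. Cut the paths counted by $W(v)$ at their first site outside $S'$. This gives
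$$e^{-y-4t}\le Y_{y+7t}(v)W(v)\le\sum_{z\in\cR\setminus S'}Y_{y+7t}(z)W(z)\le e^{-y-5t},$$
a contradiction.

Consequently $S_{7it}$ misses $B$ with probability at most $(1-p)^i$. If it meets $B$ and $i\ge1$, then $L_\cR(A,B)\ge-8it$.
\end{proof}

The second is a finite-size criterion. Given $\mu$ and $n,r\in\N$, let $Y_{\rm side}$ be the maximum of $e^{\mu L(u,v)}$ over $u\in[0,n)\times[0,r)^d$ and $v$ with $t_v-t_u\le n$ and $\|x_v-x_u\|=r$. Define $Y_{\rm top}$ likewise, with $t_v-t_u=n$ and $\|x_v-x_u\|\le r$. Below, $c_d$ and $C_d$ depend only on $d$.

\begin{lemma}\label{lem:cross}
If $\mu\le\mu_0$, $(2n+1)^{(d+1)\mu}\le2$ and $h\ge0$, then
$$Q(Y_{\rm side})\ge c_de^{-hr}\quad\text{or}\quad Q(Y_{\rm top})\ge c_de^{n\Lambda(\mu,h)-hr}.$$
\end{lemma}
\begin{proof}
Suppose that $Y_t\ge0$ depends on the field before time $t$, and $Y_t'\ge0$ on the field from time $t$ on. With $Y^*_t=\max_{s\le t}Y_s$,
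$$\max_tY_tY'_t\le\sum_s(Y^*_s-Y^*_{s-1})\max_{t\ge s}Y'_t.$$
Hence $Q(\max Y_tY_t')\le Q(\max Y_t)Q(\max Y_t')$.

Cut a path from $0$ to $(m,x)$ whenever the duration since the last cut reaches $n$ or the displacement reaches $r$. If there are $N$ complete pieces, then $N\ge m/n-1$ and $x_1\le r(N+1)$. At most $m/n$ pieces have duration $n$. Each cut point has at most $(2n+1)^{d+1}$ choices, which costs a factor $2$ after taking the $\mu$-th power. Its box in the tiling by $[0,n)\times[0,r)^d$ has at most $2\cdot3^d$ choices.

Put $b=4\cdot3^de^{hr}$ and $y=\max(1,4bQ(Y_{\rm top}))$, and suppose that $bQ(Y_{\rm side})<1/4$. Sum over the boxes and the types of the pieces, applying the inequality above repeatedly. We get
$$Q\big(e^{\mu L(0,(m,x))+hx_1}\big)\le C'\sum_{N\ge m/n-1}2^N4^{-N}y^{m/n}\le4C'(y/2)^{m/n},$$
with $C'$ independent of $(m,x)$. The left side is supermultiplicative along multiples of $(m,x)$. So $1\le e^{n\Lambda(\mu,h)}\le y/2$, which is the second alternative.
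\end{proof}

The third compares boxes with points. Let $D(n)$ be the maximum of $[L(0,v)]$ over admissible $v$ with $t_v\le n$, or $0$ if there are none. For $n\ge K\ge5$, a \emph{$K$-cell} is the set of sites of one parity in a translate of $[0,n/K)\times[0,\kappa w(n)/K)^d$. Write $u^\pm=u\pm(2\lceil n/K\rceil,0)$.

\begin{lemma}\label{lem:cell}
Let $A\ni u$ and $B\ni v$ be $K$-cells, and $D=D(5n/K)$. For $y\in\R$ and $b\ge1$,
\begin{equation}\label{eq:apex}
Q(L(u^-,v^+)\ge y-2bD)\ge(1-2e^{-b})^2Q(L(A,B)\ge y).
\end{equation}
Moreover, for $\mu>0$ and $\cB$ as in Lemma \ref{lem:connect}(ii),
\begin{equation}\label{eq:cellmom}
Q(e^{\mu L(A,B)})\le2e^{4\mu D}Q(e^{\mu L(u^-,v^+)}),\qquad Q(e^{\Xi(\cB)})\le C_dK^{2d+2}e^{4D/E(n)}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\theta$ is non-increasing, $v^+-z$ is admissible for $z\in B$, with duration at most $5n/K$. Take the earliest $z\in B$ with $L(A,z)\ge y$, breaking ties by a fixed order. The field from time $t_z$ on is independent of this choice. So $L(z,v^+)\ge-bD$ with conditional probability at least $1-2e^{-b}$. Repeat backward from the latest $z\in A$ with $L(z,v^+)\ge y-bD$. This proves \eqref{eq:apex}. Taking $b=2$ and integrating gives the first bound in \eqref{eq:cellmom}. Summing it over pairs of cells and using \eqref{eq:moment} gives the second.
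\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:connect}]
(i) We show by induction on $m$ that $[L(0,v)]\le B_0E(m)$ for admissible $v=(m,x)$. Let $C_*=C_*(d)$ be the constant in \eqref{eq:rec} below. Choose $K\ge16$ with $C_*(5/K)^\eta\le1/2$, and set
$$B_0=2C_*M(MK)^{2d+2},\qquad K'=5(8B_0)^{1/\eta}.$$
Since $K'$ is polynomial in $M$, we can fix a large $M$ with $C_d(MK')^{2d+2}\le e^{M/10}$. Put $n=2\lfloor m/(16d)\rfloor$. For $m$ above a threshold independent of $A_0$, we have $n\ge K'$, $w(n)\ge2$ and $8dn\le m\le9dn$. Take $A_0\ge M$ so large that the claim below this threshold follows from (AS1), that $\xi\ge e^{-A_0}$, and that $E(n')\ge2(d+1)\ln(20n')$ for all $n'\ge1$.

Write $E=E(n)$, $w=w(n)$ and $\cR=[-n,3n]\times[-30Mw,30Mw]^d$. The induction hypothesis and \eqref{eq:E} give $D(5n/K')\le E/8$. Apply \eqref{eq:cellmom} to $K'$-cells, recalling that $\Lambda(A_0/E,0)\le1/n$. We obtain
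\begin{equation}\label{eq:apriori}
Q(e^{\Xi(\cR)})\le e^{M/10},\qquad Q(e^{A_0L(\cR,\cR)/E})\le e^{A_0}.
\end{equation}

We use Lemma \ref{lem:cross} twice, with $\mu=1/E$. For $r\le Mw$, \eqref{eq:apriori} and Jensen's inequality bound the second moments of $Y_{\rm side}$ and $Y_{\rm top}$ by $e^2$. For $r=\lfloor Mw\rfloor$, the quantity $Q(Y_{\rm side})\le e^{M/10+4-M/4}$ is small. Taking $h=0$ gives $Q(Y_{\rm top})\ge c_d$. For $r=\lfloor w/2\rfloor$, \eqref{eq:theta} gives $n\Lambda(\mu,h)-hr\ge hw/2-1$. Taking $h=C_d/w$ excludes the second alternative, so $Q(Y_{\rm side})\ge c_d$. In each case the Paley--Zygmund inequality and \eqref{eq:apriori} show that, with probability at least $c_d$, we have $\Xi(\cR)\le M$ and a pair $(u,v')$ of the corresponding type has $L(u,v')\ge-C_dE$.

On this event, $L\le2ME$ for all pairs with one end in $\cR$ and duration at most $4n$. In the side case, fix an integer $0\le j\le w/2$ and cut at the sites $z$ with $\|x_z-x_u\|=j$. In the top case, fix $0\le j\le n$ and cut at $t_z-t_u=j$. By \eqref{eq:cut}, some such $z$ has $L(u,z)\ge-3ME$. This forces $\|x_z-x_u\|\le20Mw$.

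By a union bound there are nonrandom $K$-cells $A,B\subset\cR$, containing a pair $(u,z)$ with the prescribed difference, for which \eqref{eq:good} holds with $t=3ME$ and $p=c_d(MK)^{-2d-2}$. Here the ambient set in \eqref{eq:good} consists of $A$, $B$ and the sites on paths between them. Lemma \ref{lem:explore} and \eqref{eq:apex} give
$$[L(u^-,z^+)]\le\Gamma:=C_d\big(M(MK)^{2d+2}E+D(5n/K)\big).$$

Concatenate the vector $z^+-u^-$ with a reflected copy. In the side case we obtain every displacement $\pm2je_i$ with $0\le j\le w/2$, in some even time at most $4n$. In the top case we obtain displacement $0$ in every even time in $[n,2n]$. Each of these moves has $[L]\le C_d\Gamma$.

Our admissible $v$ has $\|x\|\le w$. At most $d$ single steps toward zero make all spatial coordinates even. Then $d$ moves of the first kind account for the displacement. The remaining time is even and lies in $[n,9dn]$, so at most $9d$ moves of the second kind fill it. Thus
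\begin{equation}\label{eq:rec}
[L(0,v)]\le C_*\big(M(MK)^{2d+2}E+D(5n/K)\big)\le B_0E,
\end{equation}
which completes the induction.

(ii) This follows from (i) and \eqref{eq:cellmom} with $K=5$.

(iii) By (i) and (ii), with probability at least $1/2$ we have $L(0,v)\ge-CE$ and
$$\max(L(0,z),L(z,v))\le E\big(C-\|x_z\|/(4w)\big),\qquad0\le t_z\le m.$$
If the width of $\cR$ is a large enough multiple of $w$, the paths leaving $\cR$ then have weight at most $\frac12e^{L(0,v)}$. So $L_\cR(0,v)\ge-CE-\ln2$, and Lemma \ref{lem:explore} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:record}]
Let $\mu=1/g(m)=A_0/E(m)$. Since $g(m)\ge m^\eta g(1)>2/\mu_0$, continuity gives $\Lambda(\mu,0)=1/m$. Put $m'=(2A_0)^{-1/\eta}m$. By \eqref{eq:E}, $c\le\mu E(m')\le1/2$.

Apply Lemma \ref{lem:cross} with $h=0$, $n=\lceil Mm\rceil$ and $r=\lceil M^2w(m')\rceil$, where $M$ is a new large constant. Lemma \ref{lem:connect}(ii) at scale $m'$ gives $Q(Y_{\rm side})\le CM^Ce^{CM-cM^2}$. Hence $Q(Y_{\rm top})\ge c_de^M$. The pairs in $Y_{\rm top}$ are covered by $CM^C$ pairs of $5$-cells at scale $m'$. So by \eqref{eq:cellmom}, some $v$ with $t_v\in[m,Cm]$ has $Q(e^{\mu L(0,v)})\ge2$. By \eqref{eq:moment} at scale $m'$, $Q(e^{2\mu L(0,v)})\le C$. The Paley--Zygmund inequality gives $Q(\mu L(0,v)\ge\ln\frac32)\ge c$.
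\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:var}]
We may assume that $n\ge5$ is an integer, and it suffices to bound the variance of $F(T)$ for $2n\le T\le Kn$. Put $\bar E=E(n)\ln(2K)$, so that $\ln T\le C\bar E$. By \eqref{eq:two} with $s=T-n$ and $b=n/T$, and since $b\|X(s)\|_2\le CE(n)$, the variable $G=(F(T)-F(T-n))_+$ satisfies $\|G\|_2\le C\bar E$.

Let $\cF_t$ be generated by the field before time $t$, and put $M_t=Q(F(T)\mid\cF_t)$. For each $r\le n$ fix $v_r\in\LL$ at time $r$ with $[L(0,v_r)]\le CE(n)$. Continuing along such a vector from the best endpoint at time $T-n$ shows that
$$Q\big((F(T-n)-F(T-r))_+^2\mid\cF_{T-n}\big)\le C\bar E^2,\qquad0\le r\le n.$$
In particular, $\|M_T-M_{T-n}\|_2\le\|F(T)-F(T-n)\|_2\le C\bar E$.

Let $s\le t\le T-n$ with $r=t-s\le n$. Delete the times $[s,t)$ and translate the later field by $-v_r$. Let $F'$ be the value of $F(T-r)$ in the resulting field. Then $Q(F'\mid\cF_t)=Q(F(T-r)\mid\cF_s)$, so
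$$M_s-M_t=Q(F(T)-F(T-r)\mid\cF_s)+Q(F'-F(T)\mid\cF_t).$$
The best crossing point at time $s$ for $F'$ is independent of the deleted field. Inserting a passage along $v_r$ at this point gives $Q((F'-F(T))_+\mid\cF_s)\le C\bar E$. Hence $Q((M_s-M_t)_+\mid\cF_s)\le Q(G+C\bar E\mid\cF_s)$. Since $M$ is a martingale, the same bound holds for $(M_t-M_s)_+$.

We finish with an argument of Garsia \cite{Ga}. By (AS1) and (AS2), $Y=\max_i|M_{i+1}-M_i|$ has $\|Y\|_2\le C\ln T$. Put $N_i=M_{s+i}-M_s$ and $S_i=\max_{l\le i}N_l$. Telescoping $(N_r-S_i)_+^2$ gives
$$(N_r)_+^2\le2\sum_{i=1}^r(S_i-S_{i-1})\big((N_r-N_i)_++Y\big).$$
Therefore $Q((N_r)_+^2)\le2Q(S_r(G+C\bar E+Y))\le C\bar E\|N_r\|_2$, by Doob's inequality. The same applies to $-N$, so $\|M_t-M_s\|_2\le C\bar E$. Adding orthogonal increments, $\operatorname{Var}F(T)\le CK\bar E^2\le CK^{4/3}E(n)^2$.
\end{proof}

\begin{thebibliography}{BDMMZ}
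\bibitem[Al]{Al} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997).
\bibitem[ABR]{ABR} S.~Armstrong and A.~Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.
\bibitem[BDMMZ]{BDMMZ} J.~Baik, P.~Deift, K.~McLaughlin, P.~Miller and X.~Zhou, \emph{Optimal tail estimates for directed last passage site percolation with geometric random variables}, Adv. Theor. Math. Phys. \textbf{5} (2001).
\bibitem[BGS]{BGS} R.~Basu, S.~Ganguly and A.~Sly, \emph{Upper tail large deviations in first passage percolation}, Comm. Pure Appl. Math. \textbf{74} (2021).
\bibitem[BSS]{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first passage percolation: concentration and scaling relations}, arXiv:2312.14143.
\bibitem[BA]{BA} I.~Ben-Ari, \emph{Large deviations for partition functions of directed polymers and some other models in an IID field}, arXiv preprint, April 2007.
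\bibitem[Ch]{Ch} L.~Chayes, \emph{On the critical behavior of the first passage time in $d\ge3$}, Helv. Phys. Acta \textbf{64} (1991).
\bibitem[CGM]{CGM} M.~Cranston, D.~Gauthier and T.~S. Mountford, \emph{On large deviation regimes for random media models}, Ann. Appl. Probab. \textbf{19} (2009).
\bibitem[GH]{GH} S.~Ganguly and M.~Hegde, \emph{Optimal tail exponents in general last passage percolation via bootstrapping \& geodesic geometry}, arXiv:2007.03594.
\bibitem[Ga]{Ga} A.~M. Garsia, \emph{Martingale inequalities}, Benjamin, 1973.
\bibitem[HZ]{HZ} T.~Halpin-Healy and Y.-C. Zhang, \emph{Kinetic roughening phenomena, stochastic growth, directed polymers and all that}, Phys. Rep. \textbf{254} (1995).
\bibitem[K]{K} H.~Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986.
\bibitem[LMR]{LMR} M.~L\"owe, F.~Merkl and S.~Rolles, \emph{Moderate deviations for longest increasing subsequences: the lower tail}, J. Theoret. Probab. \textbf{15} (2002).
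\bibitem[MG]{MG} C.~Monthus and T.~Garel, \emph{Disorder-dominated phases of random systems: relations between tails exponents and scaling exponents}, arXiv:0710.2198.
\bibitem[Pr]{Pr} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973).
\bibitem[Ve]{Ve} J.~Verges, \emph{Large deviation principle at speed $n^d$ for the random metric in first-passage percolation}, arXiv preprint, 2024.
\end{thebibliography}
\end{document}
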